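\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\so}{\mathfrak{so}}

\title{Real forms for the monodromy of opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact Riemann surface of genus at least two. We show that a
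Hermitian form preserved by the monodromy of a linear differential equation
without singular points on $X$ has signature $(p,q)$ with $|p-q|\leq 1$.
The proof combines the positivity of a Hermitian intersection form with a
Chern class computation on the Jacobian of $X$. We deduce the conjecture of
Etingof, Frenkel and Kazhdan that real opers have monodromy in the split real
form, for the types $A_n$, $B_n$, $C_n$ and $G_2$. A second argument gives the
types $D_4$, $F_4$ and $E_6$. The types $D_n$ $(n\geq 5)$, $E_7$ and $E_8$
remain open.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\geq 2$ and let $G$ be a complex
simple algebraic group, equipped with the conjugation of its split real form
$G(\bR)$. A $G$-oper on $X$ is called \emph{real} if its monodromy
$\rho:\pi_1(X)\to G$ is conjugate to $\bar\rho$. Such opers are expected to label
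the spectrum in the analytic Langlands correspondence. Etingof, Frenkel and
Kazhdan observe that the image of $\rho$ lies in an inner form of $G(\bR)$, and
they conjecture that this form is always the split one
\cite[Remark 1.9]{EFK}, see also \cite{EFK2}.

Starting from the positivity argument of \cite{BFGKR} we prove the following
theorem.

\begin{theorem}\label{T1}
Assume that $G$ is not of type $D_n$ with $n\geq 5$, $E_7$ or $E_8$. Then the
monodromy of every real $G$-oper on $X$ is conjugate into $G(\bR)$.
\end{theorem}

This falls short of the full conjecture. In the excluded types we only shorten
the list of possible exceptions, see Proposition \ref{list}.

The types $A$, $B$, $C$ and $G_2$ come from our main result, Theorem \ref{main},
which concerns scalar differential equations of any order. It says that their
monodromy is never quaternionic, and that an invariant Hermitian form has
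signature $(p,q)$ with $|p-q|\leq 1$. In these types it determines all the real
forms, inner or not, that can contain the monodromy of an oper: they are the
quasi-split ones (Corollary \ref{quasisplit} and subsection \ref{sharp}).

The conjecture was known for $\SL_2$ and $\PGL_2$ \cite{Faltings,Goldman,GKM}.
Its analogue for punctured curves is proved in \cite{EFK} by means of the regular
unipotent monodromy at a puncture, which is not available here. A different
conjecture of \cite{EFK} asks that real opers form a discrete set. This is due to
Faltings \cite{Faltings} in rank one. Wakabayashi \cite{Wakabayashi} treated
opers induced from rank one, and Dimakis and Wentworth \cite{DW} recently treated
$\SL_n$. We do not use these results.

Bergeron, Falbel, Guilloux, Koseleff and Rouillier \cite[section 6]{BFGKR},
extending an argument of Choi \cite{Choi}, obtain local rigidity for
$3$-manifold groups in the following way. They pair a tangent vector with its
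complex conjugate under a symplectic form and write the result as a sum of local
terms of the same sign. The tangent space then avoids every subspace on which
this pairing has to vanish. We apply this idea to the holomorphic one-forms with
values in $\Sym^2V$ or $\Lambda^2V$, where $V$ is the local system of solutions.
For a single local system it only gives a transversality statement, which says
nothing about $(p,q)$. But the positivity survives twisting by any unitary
character of $\pi_1(X)$. It therefore produces an isomorphism between two vector
bundles on the torus of characters. The first Chern class of one of them depends
only on the order of the equation. That of the other is given by the signature,
as in Lusztig's signature theorem for families \cite{Lusztig}. Comparing the two
gives the theorem.

\section{Opers}

We write $K$ for the canonical bundle of $X$ and $\Gamma$ for $\pi_1(X)$. We
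identify the universal cover of $X$ with the disc $\bD$, with coordinate
$z=x+iy$.

\subsection{Developing maps}\label{dev}
Fix a Borel subgroup $B=HN$ of $G$, with Lie algebra
$\mathfrak b=\mathfrak h\oplus\mathfrak n$ and simple roots $\alpha_i$. Let $f_i$
be a root vector for $-\alpha_i$ and put $f=\sum f_i$. In a flat trivialization
over $\bD$, a \emph{$G$-oper} \cite{BD} is a representation $\rho:\Gamma\to G$
together with a holomorphic map $\varphi:\bD\to G$ such that
\begin{equation}\label{oper}
\varphi^{-1}\varphi'\in f+\mathfrak n,\qquad
\varphi(\gamma z)\in\rho(\gamma)\varphi(z)B\quad(\gamma\in\Gamma).
\end{equation}
Comparing the coefficients of the $f_i$ shows that the $H$-component $h$ of
$\varphi(z)^{-1}\rho(\gamma)^{-1}\varphi(\gamma z)$ satisfies
\begin{equation}\label{cocycle}
\alpha_i(h)=\gamma'(z)\quad\text{for all } i.
\end{equation}
An oper pulls back to an oper on any finite unramified cover of $X$.

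\subsection{Opers of rank $n$}\label{rankn}
An \emph{oper of rank $n$} is a flat vector bundle $(V,\nabla)$ on $X$ that has a
filtration by holomorphic subbundles
$$0=F_0\subset F_1\subset\dots\subset F_n=V,\qquad \rk F_k=k,$$
such that, for $1\leq k<n$, we have $\nabla F_k\subset F_{k+1}\otimes K$ and
$\nabla$ induces an isomorphism
$$F_k/F_{k-1}\longrightarrow (F_{k+1}/F_k)\otimes K.$$
This is the intrinsic form of a scalar differential equation of order $n$ without
singular points. Since $\deg V=0$ we have
\begin{equation}\label{degrees}
\deg (F_k/F_{k-1})=(n+1-2k)(g-1).
\end{equation}
If $u$ is a local generator of $F_1$, then $u,u',\dots,u^{(n-1)}$ is a frame of
$V$. In a flat trivialization the values of $u$ therefore span the fibre. The
dual $V^*$, filtered by the annihilators of the $F_k$, is again an oper.

By \eqref{oper}, a $G$-oper gives an oper of rank $n$ in every $n$-dimensional
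representation of $G$ on which $f$ acts with a single Jordan block. The standard
representations in types $A$, $B$, $C$ and the $7$-dimensional representation of
$G_2$ have this property.

\subsection{Twists}
Let $T=\mathrm{Hom}(\Gamma,\mathrm U(1))$, the Jacobian of $X$. A character
$\chi\in T$ defines a flat unitary line bundle, which is a holomorphic line
bundle of degree zero. We denote by $E_\chi$ its tensor product with a bundle
$E$. These line bundles are the restrictions to $X\times\{\chi\}$ of a Poincar\'e
bundle on $X\times T$, whose first Chern class $c$ lies in
$H^1(X)\otimes H^1(T)$. We have
$$c^2=-2\,\eta\,\theta,$$
where $\eta$ is the positive generator of $H^2(X)$ and $\theta\in H^2(T,\bQ)$ is
the class of the theta divisor \cite[Chapter VIII, \S 2]{ACGH}. In particular
$\theta\neq 0$.

\subsection{}\label{index}
We shall use the index theorem for families \cite{AS} in the following form. Let
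$E$ be a smooth complex vector bundle on $X$. Consider a family of operators on
the $E_\chi$, $\chi\in T$, with the principal symbol of $\bar\partial$. Its index
is a virtual bundle on $T$ with Chern character
$\int_X\mathrm{ch}(E)\,e^{c}\,\mathrm{Td}(X)$. Hence it has
\begin{equation}\label{inddbar}
\text{rank }\ \deg E-(g-1)\rk E,\qquad c_1=-(\rk E)\,\theta .
\end{equation}
The conjugate of an operator with the symbol of $\partial$ is an operator with
the symbol of $\bar\partial$ on the conjugate bundle. This replaces $\deg E$ by
$-\deg E$ and $c$ by $-c$, and it conjugates the index. So the index of a family
with the symbol of $\partial$ has
\begin{equation}\label{indd}
\text{rank }\ -\deg E-(g-1)\rk E,\qquad c_1=+(\rk E)\,\theta .
\end{equation}

\section{The Hermitian form}

In this section $W$ is any flat vector bundle on $X$ with a flat non-degenerate
Hermitian form $(\cdot,\cdot)$ of signature $(a,b)$. Hermitian forms are linear
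in the first variable. Every twist $W_\chi$ inherits such a form.

\subsection{}
On smooth one-forms with values in $W_\chi$ we define the Hermitian form
$$\Omega(\xi,\zeta)=i\int_X(\xi\wedge\zeta).$$
If we write locally $\xi=\xi_1\,dz+\xi_2\,d\bar z$, then
\begin{equation}\label{Omega}
\Omega(\xi,\xi)=2\int_X\big((\xi_1,\xi_1)-(\xi_2,\xi_2)\big)\,dx\,dy .
\end{equation}
When $W$ is the complexified adjoint bundle of a real representation and
$\chi=1$, the number $\Omega(\xi,\xi)$ is a constant times the symplectic pairing
of $\xi$ with $\bar\xi$. By Stokes' theorem, exact forms are
$\Omega$-orthogonal to closed forms. Thus for every closed form $\xi$ and every
smooth section $s$ we have
\begin{equation}\label{stokes}
\Omega(\xi-\nabla s,\xi-\nabla s)=\Omega(\xi,\xi).
\end{equation}

\subsection{}\label{splitting}
Choose a smooth orthogonal splitting $W=W_+\oplus W_-$, where the form is
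positive definite on $W_+$ and negative definite on $W_-$. Put
$$\delta(W)=\deg W_+-\deg W_- .$$
Denote by $\mathcal A^{p,q}$ the smooth forms of type $(p,q)$. The space of
smooth $W_\chi$-valued one-forms is the direct sum of
$$\mathcal P_\chi=\mathcal A^{1,0}(W_{+,\chi})\oplus\mathcal A^{0,1}(W_{-,\chi})
\quad\text{and}\quad
\mathcal N_\chi=\mathcal A^{0,1}(W_{+,\chi})\oplus\mathcal A^{1,0}(W_{-,\chi}).$$
By \eqref{Omega}, $\Omega$ is positive definite on $\mathcal P_\chi$ and negative
definite on $\mathcal N_\chi$. Let $\pi$ be the projection onto $\mathcal P_\chi$
along $\mathcal N_\chi$, and let
$$D_\chi=\pi\circ\nabla:\mathcal A^0(W_\chi)\longrightarrow\mathcal P_\chi,
\qquad C_\chi=\operatorname{Coker}D_\chi .$$
The following proposition is a form of the computation in \cite{Lusztig}.

\begin{proposition}\label{C}
Assume that no $W_\chi$ has a non-zero flat section.
\begin{enumerate}
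\item The spaces $C_\chi$ form a vector bundle $C$ on $T$, with
$$\rk C=(g-1)\rk W+\delta(W),\qquad c_1(C)=-(a-b)\,\theta .$$
\item If $\xi$ is a closed form and $\pi\xi$ has zero image in $C_\chi$, then
$\Omega(\xi,\xi)\leq 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Up to terms of order zero, $D_\chi$ is the direct sum of $\partial$ on
$W_{+,\chi}$ and $\bar\partial$ on $W_{-,\chi}$. In particular it is elliptic. If
$D_\chi s=0$, then $\nabla s$ belongs to $\mathcal N_\chi$, while
$\Omega(\nabla s,\nabla s)=0$ by \eqref{stokes}. Hence $\nabla s=0$, and so
$s=0$. The cokernels of a smooth family of injective elliptic operators form a
vector bundle, which represents the opposite of the index. The first point now
follows from \eqref{indd} for $W_+$ and \eqref{inddbar} for $W_-$.

For the second point, write $\pi\xi=D_\chi s$. Then $\xi-\nabla s$ belongs to
$\mathcal N_\chi$ and we conclude by \eqref{stokes}.
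\end{proof}

\section{Holomorphic one-forms}

Let $V$ be an oper of rank $n\geq 2$. No Hermitian form is involved in this
section. We first put holomorphic one-forms in a normal form, and then build a
second vector bundle on $T$.

\begin{lemma}\label{normal}
Let $E$ be a flat vector bundle on $X$. Every
$\xi\in H^0(V\otimes E\otimes K)$ can be written
$$\xi=\zeta+\nabla s,\qquad \zeta\in H^0(F_1\otimes E\otimes K),\quad
s\in H^0(V\otimes E).$$
\end{lemma}

\begin{proof}
Consider the map between sheaves of holomorphic sections
$$F_{n-1}\otimes E\longrightarrow (V/F_1)\otimes E\otimes K,\qquad
s\longmapsto\nabla s \bmod F_1 .$$
It sends $F_k\otimes E$ into $(F_{k+1}/F_1)\otimes E\otimes K$, and it induces
isomorphisms on the graded pieces. It is therefore an isomorphism of sheaves of
vector spaces. Take for $s$ the preimage of the class of $\xi$.
\end{proof}

\subsection{}\label{W}
From now on we put $m=\lfloor n/2\rfloor$ and
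$$W=\Sym^2V\ \text{ if $n$ is even},\qquad W=\Lambda^2V\ \text{ if $n$ is odd}.$$
We regard $W$ as a flat direct summand of $V\otimes V$. It has a decreasing
filtration by the holomorphic subbundles
$$W^j=W\cap\sum_{n+1-k-l\,\geq\, j}F_k\otimes F_l ,$$
which satisfy $\nabla W^j\subset W^{j-1}\otimes K$. By \eqref{degrees}, the
quotient $\gr^jW=W^j/W^{j+1}$ is a direct sum of line bundles of degree
$j(2g-2)$. We denote their number by $m_j$.

In a local coordinate, the map $\gr^jW\to\gr^{j-1}W\otimes K$ induced by $\nabla$
is the lowering operator of $\mathfrak{sl}_2$. The representation in question is
the symmetric or exterior square of the irreducible representation of dimension
$n$. With our choice of $W$, the Clebsch--Gordan formula shows that it is the sum
of $m$ irreducible representations, of dimensions $3,7,\dots,4m-1$. None of them
is trivial. Hence the lowering operator is injective on $\gr^jW$ for $j\geq 0$,
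and
\begin{equation}\label{count}
m_1=m,\qquad \sum_{j\geq 1}(2j+1)(m_j-m_{j+1})=\rk W .
\end{equation}

\begin{lemma}\label{exact}
Let $\chi\in T$.
\begin{enumerate}
\item The bundle $W_\chi$ has no non-zero flat section.
\item If $s\in H^0(W_\chi)$ and $\nabla s\in H^0(W^1_\chi\otimes K)$, then
$s\in H^0(W^2_\chi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be a non-zero holomorphic section of $W_\chi$, and let $j$ be the largest
integer such that $s$ takes its values in $W^j_\chi$. Then $s$ has a non-zero
image in $H^0(\gr^jW_\chi)$. Since line bundles of negative degree have no
sections, $j\geq 0$. By \ref{W}, $\nabla s$ has a non-zero image in
$\gr^{j-1}W_\chi\otimes K$. In particular $\nabla s\neq 0$. Moreover $\nabla s$
can take its values in $W^1_\chi\otimes K$ only if $j-1\geq 1$.
\end{proof}

\begin{proposition}\label{L}
The spaces
$$L_\chi=H^0(W^1_\chi\otimes K)\big/\nabla H^0(W^2_\chi)$$
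form a vector bundle $L$ on $T$, with
$$\rk L=(g-1)\rk W,\qquad c_1(L)=-m\,\theta .$$
\end{proposition}

\begin{proof}
Both $W^1_\chi\otimes K$ and $W^2_\chi$ are iterated extensions of line bundles
of degree at least $4g-4$, so their $H^1$ vanishes. Their spaces of sections thus
form vector bundles on $T$, and these represent the indices of the corresponding
families of $\bar\partial$-operators. By Lemma \ref{exact}, $\nabla$ embeds the
second bundle in the first. Now \eqref{inddbar} gives
$$c_1(L)=-(\rk W^1-\rk W^2)\,\theta=-m_1\theta$$
and
$$\rk L=(g-1)\Big(\sum_{j\geq1}(2j+1)m_j-\sum_{j\geq 2}(2j-1)m_j\Big).$$
We conclude by \eqref{count}.
\end{proof}

\section{The signature of an oper}

We can now state and prove the main theorem.

\begin{theorem}\label{main}
Let $V$ be an oper of rank $n\geq 2$ on $X$.
\begin{enumerate}
\item If $V$ carries a flat non-degenerate Hermitian form of signature $(p,q)$,
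then $|p-q|\leq 1$.
\item There is no flat antilinear endomorphism $J$ of $V$ with $J^2=-1$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of the first point]
Let $\langle\cdot,\cdot\rangle$ be the Hermitian form. We equip $V\otimes V$ with
the flat Hermitian form
$$(u\otimes w,\;u_1\otimes w_1)=\langle u,w_1\rangle\,\langle w,u_1\rangle .$$
It is the usual induced form on $\Sym^2V$ and its opposite on $\Lambda^2V$, and
these two summands are orthogonal. In particular it is non-degenerate on $W$. Its
signature $(a,b)$ on $W$ satisfies
\begin{equation}\label{ab}
a-b=\frac{n+(p-q)^2}{2}\ \text{ if $n$ is even},\qquad
a-b=\frac{n-(p-q)^2}{2}\ \text{ if $n$ is odd}.
\end{equation}
Indeed, let $S$ be the diagonal involution of $\bC^n$ with $p$ entries $1$ and
$q$ entries $-1$. Its traces on $\Sym^2$ and on $\Lambda^2$ are
$\frac12((p-q)^2+n)$ and $\frac12((p-q)^2-n)$.

The reason for choosing this form is that it is non-negative on decomposable
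tensors, whatever the signature. This leads to the following lemma, on which the
proof rests.

\begin{lemma}\label{positive}
For every $\chi\in T$ the form $\Omega$ is positive definite on $L_\chi$.
\end{lemma}

\begin{proof}
Holomorphic one-forms are closed, so $\Omega$ is well defined on $L_\chi$. Let
$\xi\in H^0(W^1_\chi\otimes K)$. We view $\xi$ as a form with values in
$V\otimes V_\chi$ and write $\xi=\zeta+\nabla s$ as in Lemma \ref{normal}. In a
flat local trivialization
$$\zeta=u(z)\otimes w(z)\,dz,$$
where $u$ generates $F_1$ and $w$ is holomorphic. By \eqref{stokes} and
\eqref{Omega},
\begin{equation}\label{square}
\Omega(\xi,\xi)=\Omega(\zeta,\zeta)
=2\int_X|\langle w(z),u(z)\rangle|^2\,dx\,dy\ \geq\ 0 .
\end{equation}

Suppose that the integral vanishes. The function $\langle w(z),u(t)\rangle$ is
holomorphic in $z$, antiholomorphic in $t$ and zero for $t=z$. It is therefore
identically zero. Since the vectors $u(t)$ span the fibre, $w=0$. Thus
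$\xi=\nabla s$. After projecting $s$ to the flat direct summand $W_\chi$, we may
assume that $s\in H^0(W_\chi)$. Lemma \ref{exact} then shows that
$s\in H^0(W^2_\chi)$. So $\xi$ is zero in $L_\chi$.
\end{proof}

By Lemma \ref{exact}, Proposition \ref{C} applies to $W$. Since
$\pi\nabla s=D_\chi s$, the projection $\pi$ induces a morphism of vector bundles
on $T$
\begin{equation}\label{map}
L\longrightarrow C .
\end{equation}
On its kernel $\Omega$ is non-positive by Proposition \ref{C}, and positive
definite by Lemma \ref{positive}. Hence \eqref{map} is injective on every fibre.
Comparing the ranks given by Propositions \ref{C} and \ref{L}, we obtain
$\delta(W)\geq 0$.

The Hermitian form identifies the conjugate flat bundle $\overline V$ with $V^*$,
so $\overline V$ is also an oper with a flat Hermitian form. The bundle attached
to it in \ref{W} is $\overline W$, with the splitting
$\overline{W_+}\oplus\overline{W_-}$. The previous inequality for $\overline V$
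therefore reads $-\delta(W)\geq 0$. It follows that $\delta(W)=0$ and that
\eqref{map} is an isomorphism.

The two first Chern classes are thus equal. Since $\theta\neq0$ we get
$$a-b=m=\lfloor n/2\rfloor .$$
By \eqref{ab} this means that $p-q=0$ if $n$ is even, and that $(p-q)^2=1$ if $n$
is odd.
\end{proof}

\begin{remark}
For $n=2$ and $\chi=1$, formula \eqref{square} is the kind of positivity used by
Faltings \cite{Faltings}. In the untwisted case Lemma \ref{positive} is a
transversality statement, close to the subject of \cite{Wakabayashi,DW}, and we
claim no novelty for it. The signature only appears when $\chi$ varies.
\end{remark}

\begin{proof}[Proof of the second point]
Suppose that $J$ exists. Conjugation by $J$ is an antilinear involution of the
algebra $\mathrm{End}\,V=V\otimes V^*$, and it conjugates traces. So
$$(A,A_1)=\tr(AJA_1J^{-1})$$
is a flat non-degenerate Hermitian form. For $A=u\otimes\lambda$ we find
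$$(A,A)=\lambda(Ju)\,\overline{\lambda(J^{-1}u)}=-|\lambda(Ju)|^2 .$$
Lemma \ref{normal} with $E=V^*$, together with \eqref{stokes}, then shows that
$\Omega(\xi,\xi)\leq0$ for every $\xi\in H^0(\mathrm{End}\,V\otimes K)$. But
$(\mathrm{Id},\mathrm{Id})=n$, so $\Omega(\xi,\xi)>0$ if
$\xi=\omega\cdot\mathrm{Id}$ with $\omega$ a non-zero holomorphic one-form. This
is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T1} in types $A$, $B$, $C$ and $G_2$}
\label{reduction}
Let $\rho$ be the monodromy of a real $G$-oper. By \cite[Remark 1.9]{EFK}, the
group $\rho(\Gamma)$ is fixed pointwise by an antiholomorphic involution $\sigma$
of $G$, which differs from the split conjugation by an inner automorphism. It is
enough to prove that $\sigma$ defines a split form of the Lie algebra
$\mathfrak g$. Indeed $\sigma$ is then conjugate to the split conjugation by an
automorphism of $\mathfrak g$. This automorphism may be taken inner, because
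diagram automorphisms commute with the split conjugation.

Recall that an inner form of the split form is split as soon as it is
quasi-split. Theorem \ref{T1} in these four types thus follows from Corollary
\ref{quasisplit} below. To apply Theorem \ref{main} we need linear
representations, which the next lemma provides.

\begin{lemma}\label{cover}
Suppose that the monodromy of a $G$-oper on $X$ is fixed by an antiholomorphic
involution $\sigma$. Let $\widetilde G$ be the simply connected cover of $G$.
Then on some finite unramified cover of $X$ the oper lifts to a
$\widetilde G$-oper whose monodromy is fixed by $\sigma$.
\end{lemma}

\begin{proof}
Let $Z$ be the kernel of $\widetilde G\to G$. The obstruction to lifting $\rho$
lies in $H^2(X,Z)$, so it vanishes on a cover of degree $|Z|$. The map $\varphi$
lifts because $\bD$ is simply connected. For a lift $\tilde\rho$, the map
$\gamma\mapsto\sigma(\tilde\rho(\gamma))\tilde\rho(\gamma)^{-1}$ is a
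homomorphism to $Z$. We pass to the cover defined by its kernel.
\end{proof}

\begin{corollary}\label{quasisplit}
Let $G$ be of type $A$, $B$, $C$ or $G_2$. Every real form of $G$ that contains
the monodromy of a $G$-oper on $X$ is quasi-split.
\end{corollary}

\begin{proof}
By Lemma \ref{cover} we may assume that $G$ is simply connected. Let $V$ be the
oper associated with the representation named in \ref{rankn}. We go through the
real forms \cite[Chapter VI]{Knapp}.

The forms $\SL_k(\mathbb H)$ and $\mathrm{Sp}(p,q)$ commute with a quaternionic
structure on $V$, so they are excluded by the second point of Theorem \ref{main}.
The forms $\SU(p,q)$ and $\mathrm{Spin}(p,q)$ preserve a Hermitian form of
signature $(p,q)$ on $V$. The first point gives $|p-q|\leq1$, so these forms are
quasi-split. The compact form of $G_2$ preserves a definite form in dimension
$7$, and is excluded as well. The remaining forms are $\SL_n(\bR)$,
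$\mathrm{Sp}_{2n}(\bR)$ and the split form of $G_2$.
\end{proof}

\section{The other types}

In types $D$, $E$ and $F$ no representation turns a $G$-oper into an oper of rank
$n$. Some positivity is still available, one simple root at a time. In this
section $G$ is simply connected and $(\rho,\varphi)$ is a $G$-oper whose
monodromy is fixed by an antiholomorphic involution $\sigma$, as in Lemma
\ref{cover}. We put $B_z=\varphi(z)B\varphi(z)^{-1}$.

\begin{lemma}\label{generic}
The set $U$ of points $z\in\bD$ such that $B_z$ is opposite to $\sigma(B_z)$ is
open and dense.
\end{lemma}

\begin{proof}
Fix a Borel subgroup $B'$. It has finitely many orbits on $G/B$, and they are
locally closed. So on some open subset of $\bD$ the curve $\varphi(z)B$ stays in
a single orbit. At a point $z$ of this subset, \eqref{oper} gives
$f\in\mathfrak b+\Ad(\varphi(z)^{-1})\mathfrak b'$. Choose $b\in B$ such that
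$\mathfrak b''=\Ad(b\varphi(z)^{-1})\mathfrak b'$ contains $\mathfrak h$. The
element $\Ad(b)f$ lies in $\mathfrak b+\mathfrak b''$ and has a non-zero
component along each $f_i$. Hence $\mathfrak b''$ contains all the $f_i$, which
means that $B'$ is opposite to $B_z$.

Now $B_z$ is opposite to $\sigma(B_t)$ exactly when a certain product of matrix
coefficients of $\sigma(\varphi(t))^{-1}\varphi(z)$ is non-zero. This function is
holomorphic in $z$ and antiholomorphic in $t$. We have just seen that it is not
identically zero. Its restriction to $t=z$ is therefore a non-zero real analytic
function.
\end{proof}

\subsection{}
For $z\in U$ the group $H_z=B_z\cap\sigma(B_z)$ is a $\sigma$-stable maximal
torus. We use $B_z$ to label its simple roots. Then
$\sigma\alpha_i=-\alpha_{i^*}$, where $i\mapsto i^*$ is an involution of the
Dynkin diagram that does not depend on $z$. If $\sigma$ is inner to the split
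form, it is the opposition involution.

Suppose that $i^*=i$. The root $\alpha_i$ is then imaginary, and the
corresponding subalgebra $\mathfrak{sl}_2$ is $\sigma$-stable. The root is called
\emph{compact} or \emph{non-compact at $z$} according as the real form of this
subalgebra is $\mathfrak{su}(2)$ or $\mathfrak{su}(1,1)$. The fundamental
representation $V_i$, of highest weight $\omega_i$, is isomorphic to its
$\sigma$-conjugate dual. So it carries a non-degenerate Hermitian form invariant
under $G^\sigma$. Let $v_i$ be a highest weight vector and put
$$\tau_i=\langle\varphi v_i,\varphi v_i\rangle,\qquad
\Delta_i=\tau_i\,\partial\bar\partial\tau_i-|\partial\tau_i|^2,$$
where $\partial=\partial/\partial z$. Let $r_i$ be the sum of the coefficients of
$\omega_i$ in the basis of simple roots. Then $2r_i$ is a positive integer, and
\eqref{cocycle} gives
\begin{equation}\label{weight}
\tau_i(\gamma z)=|\gamma'(z)|^{2r_i}\tau_i(z).
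\end{equation}

\begin{lemma}\label{sign}
Let $i^*=i$ and $z\in U$. Then $\tau_i(z)\neq0$. Moreover $\Delta_i(z)>0$ if
$\alpha_i$ is compact at $z$, and $\Delta_i(z)<0$ otherwise.
\end{lemma}

\begin{proof}
The orthogonal of $\varphi(z)v_i$ is a hyperplane stable under $\sigma(B_z)$.
Since $\sigma(B_z)$ is opposite to $B_z$, this hyperplane does not contain the
highest weight line of $B_z$. So $\tau_i(z)\neq0$.

By \eqref{oper} we have $(\varphi v_i)'=\varphi f_iv_i$. Hence $\Delta_i$ is the
Gram determinant of $\varphi v_i$ and $\varphi f_iv_i$. These two vectors span
the two-dimensional representation of the $\mathfrak{sl}_2$ attached to
$\alpha_i$. A non-zero invariant Hermitian form on it is definite for
$\mathfrak{su}(2)$ and has signature $(1,1)$ for $\mathfrak{su}(1,1)$.
\end{proof}

\begin{lemma}\label{bochner}
Let $i^*=i$. For every non-zero $q\in H^0(K^{2r_i})$ we have
$$\int_X|q|^2\Delta_i\,dx\,dy<0 .$$
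\end{lemma}

\begin{proof}
This is a Bochner formula. Write $\tau=\tau_i$. By \eqref{weight}, $|q|^2\tau^2$
is a function on $X$, and both terms on the right of the identity
$$\partial\bar\partial\big(|q|^2\tau^2\big)
=|\tau q'+2q\,\partial\tau|^2+2|q|^2\Delta_i$$
are densities on $X$. Integrating shows that our integral is non-positive. If it
is zero, then $\partial(q\tau^2)=\tau(\tau q'+2q\,\partial\tau)=0$. The real
function $|q|^2\tau^2=\bar q\cdot q\tau^2$ is then antiholomorphic, hence
constant. Since $q$ has a zero, this constant is $0$. This contradicts Lemma
\ref{sign}.
\end{proof}

\begin{proposition}\label{roots}
\leavevmode
\begin{enumerate}
\item If $i^*=i$, then $\alpha_i$ is non-compact at some point of $U$.
\item Suppose that $G$ is of type $D$. Let $i$ and $k$ be end nodes attached to
the same node $j$, with $i^*=i$ and $k^*=k$. At each point of $U$, the roots
$\alpha_i$ and $\alpha_k$ are both compact or both non-compact.
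\end{enumerate}
\end{proposition}

\begin{proof}
The first point follows from Lemmas \ref{generic}, \ref{sign} and \ref{bochner}.

For the second point, note that $j^*=j$. The vector $v_i\wedge f_iv_i$ is a
highest weight vector of $\Lambda^2V_i$, of weight $2\omega_i-\alpha_i=\omega_j$.
It generates a copy of $V_j$, and on this copy the form induced from $V_i$ is a
real multiple of the form of $V_j$. Hence $\Delta_i=c_i\tau_j$ and likewise
$\Delta_k=c_k\tau_j$, with real constants $c_i$ and $c_k$. We also have
$2r_i=r_j+1=2r_k$, so Lemma \ref{bochner} applies to $i$ and $k$ with the same
$q$. It gives $c_ic_k>0$. We conclude by Lemma \ref{sign}.
\end{proof}

Together with \ref{reduction}, the next proposition completes the proof of
Theorem \ref{T1}.

\begin{proposition}\label{list}
Suppose that $G$ is of type $D$, $E$ or $F$, and that $\sigma$ is inner to the
split form but not split. Then $\mathfrak g^\sigma$ is one of
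$$\mathfrak e_{7(-5)},\qquad\mathfrak e_{7(-25)},\qquad\mathfrak e_{8(-24)},$$
or it is $\so(p,q)$ with $p+q\geq10$, $p>q\geq2$ and $p\equiv q \pmod 4$.
\end{proposition}

\begin{proof}
We use the classification of real forms in \cite[Chapter VI]{Knapp}. In these
types every involution of the Dynkin diagram fixes a node. So by the first point
of Proposition \ref{roots} some $H_z$ has a non-compact imaginary root. This
excludes the compact forms. It also excludes $\so(2n-1,1)$ and
$\mathfrak e_{6(-26)}$. Indeed these have a single conjugacy class of Cartan
subalgebras, whereas the Cayley transform in a non-compact imaginary root would
produce a second class.

In type $F_4$ all the simple roots are imaginary, so $H_z^\sigma$ is a compact
torus. In $\mathfrak f_{4(-20)}$ the $24$ long roots of such a torus are roots of
the maximal compact subalgebra $\so(9)$, hence are compact. This contradicts the
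first point of Proposition \ref{roots} for a long simple root.

The form $\so^*(2n)$ is inner to the split form only for even $n$, and then all
the simple roots are imaginary. In suitable coordinates its compact roots are the
$\pm(\varepsilon_s-\varepsilon_t)$ and its non-compact roots are the
$\pm(\varepsilon_s+\varepsilon_t)$. Every simple system has two end nodes
attached to the same node that correspond to the same pair $\{s,t\}$. One of them
is compact and the other is not. This contradicts the second point of Proposition
\ref{roots}.

In type $D_4$ the non-split forms are the compact form and
$\so(6,2)\cong\so^*(8)$, and both have been excluded. The inner forms of the
split form in types $D$, $E$ and $F$ that we have not excluded are the split
forms and those of the statement.
\end{proof}

\section{Examples}

\subsection{The uniformizing oper}\label{sharp}
Let $V_2$ be the oper of rank two given by the uniformization of $X$ and a theta
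characteristic. Its monodromy lies in $\SL_2(\bR)\cong\SU(1,1)$. The symmetric
power $\Sym^{n-1}V_2$ is an oper of rank $n$. It has both a real structure and an
invariant Hermitian form, of signature
$(\lceil n/2\rceil,\lfloor n/2\rfloor)$. So the signatures allowed by Theorem
\ref{main} do occur. The same example, through the principal embedding of
$\SL_2(\bR)$, realizes each quasi-split form in Corollary \ref{quasisplit}.

\subsection{Singular points}
The absence of singular points is essential, even if their local monodromy is
trivial. Take any $n$ linearly independent meromorphic functions on $X$. They
solve a scalar equation of order $n$ whose singular points are apparent and whose
monodromy is trivial. This monodromy preserves Hermitian forms of every
signature. The step that fails is Lemma \ref{normal}, since the graded maps of
$\nabla$ now have zeros.

\subsection{Even orthogonal groups}
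A similar difficulty is what stops our proof in type $D_n$. In the
representation of dimension $2n$ the element $f$ has two Jordan blocks, of sizes
$2n-1$ and $1$, so Lemma \ref{normal} is again unavailable. We do not know whether
the analogue of Lemma \ref{positive} holds for the adjoint bundle in the cases
left open by Proposition \ref{list}.

\end{document}
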